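\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\tR}{\tilde R}
\newcommand{\tr}{\tilde r}
\newcommand{\tp}{\tilde\varphi}
\newcommand{\tU}{\tilde\Upsilon}

\title{A wall of the G$_2$ moduli space along which\\ no calibrated cycle collapses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper shows that the moduli space of a compact manifold with G$_2$ holonomy can end, in codimension one and at finite distance, while the volumes of all associative and coassociative cycles stay bounded from below. The limit is a compact space with G$_2$ holonomy and exactly one singular point. The tangent cone at this point is the product of a line with the nodal cone, and it is approached at a logarithmic rate. The manifold is the small resolution of a twisted connected sum with nodal singularities along a circle. Because of the obstruction to the singular gluing, the size of the exceptional sphere varies along the circle, and a single sphere is pinched before the others.
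\end{abstract}
\tableofcontents

\section{Introduction}

The purpose of this paper is to describe a piece of the boundary of the moduli space of a compact G$_2$ manifold. Let $\mathcal{T}(M)$ be the space of torsion-free G$_2$ structures on a compact 7-manifold $M$ modulo isotopy. Joyce \cite{Joyce} proved that the period map $\mathcal{T}(M)\to H^3(M,\R)$ is a local diffeomorphism. So a straight line in $H^3(M,\R)$ can be lifted to $\mathcal{T}(M)$ for some time. The basic global question is what stops the lift.

In lower dimensions, degeneration is detected by calibrated cycles. In dimension 4, a non-collapsed family of hyperk\"ahler K3 surfaces becomes singular exactly when the periods of a $(-2)$-class tend to zero. In dimension 6, by Yau's theorem and the theorem of Demailly-P\u{a}un \cite{DP}, a segment of K\"ahler classes on a Calabi-Yau threefold is represented by Ricci-flat metrics until the volume of some subvariety reaches zero.

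In dimension 7, Halverson-Morrison \cite{HM} proposed to locate singular limits by the shrinking of associative or coassociative cycles. Three or four dimensional cycles do shrink in the orbifold limits of Joyce \cite{Joyce} and Joyce-Karigiannis \cite{JK}. They also shrink in the desingularization of cones by Karigiannis \cite{Karigiannis}, and Karigiannis-Lotay \cite{KLo} gave evidence that such cones form the most common part of the boundary. The main result of this paper is that calibrated cycles do not detect the boundary, even in codimension one. Let $C=\{z_1^2+z_2^2+z_3^2+z_4^2=0\}$ be the nodal cone with its Calabi-Yau cone metric.

\begin{theorem}\label{Main}
There exist a compact simply connected 7-manifold $M$, a class $\mathfrak{k}\in H^3(M,\R)$ and a non-empty open subset $U$ of a hyperplane transverse to $\mathfrak{k}$ with the following property. For every $\upsilon\in U$, a segment $\upsilon+s\mathfrak{k}$, $s_*<s\le s^*$, lifts to a path in $\mathcal{T}(M)$ which does not extend to $s_*$. There are an embedded 2-sphere $\Sigma\subset M$ and representatives $\varphi_i$ of this path at some times $s_i\to s_*$ such that:

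(1) $\varphi_i$ converges smoothly on compact subsets of $M\setminus\Sigma$ to a structure with holonomy G$_2$. Its metric completion $M_*$ is obtained by adding one point $o$, and $(M,\varphi_i)$ converges to $M_*$ in the Gromov-Hausdorff sense.

(2) The tangent cone of $M_*$ at $o$ is $\R\times C$. As $R\to0$, the maximum of $|\mathrm{Rm}|$ at distance $R$ from $o$ is comparable to $R^{-2}|\log R|$.

(3) The volumes of all non-zero associative and coassociative integral cycles of $(M,\varphi_i)$ have a positive lower bound independent of $i$.
\end{theorem}

The starting point is the work of Gao Chen \cite{Chen} on the twisted connected sums of Kovalev \cite{Kovalev} and Corti-Haskins-Nordstr\"om-Pacini \cite{CHNP}. Suppose that one building block is a small resolution of a nodal threefold, with exceptional curve $E$. Section 8 of \cite{CHNP} asks whether $\mathbb{S}^1\times E$ can be shrunk to a circle of nodes while the neck length is kept under control. On physical grounds, Guio-Jockers-Klemm-Yeh \cite{GJKY} proposed that transitions of this kind are unobstructed. Chen constructed the nodal building blocks and found an infinite dimensional obstruction space, with expected leading term proportional to $\sin\theta$ along the circle. The next theorem shows that the obstruction is really present, and that it determines the position of the wall.

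\begin{theorem}\label{Position}
In Theorem \ref{Main}, $M$ can be taken to be a twisted connected sum made from the small resolution of the nodal quadric in $\mathbb{CP}^4$ and from $\mathbb{CP}^3$, with $b_2=0$ and $b_3=145$. The period of $\upsilon+s\mathfrak{k}$ on $\mathbb{S}^1\times E$ is a fixed positive multiple of $s$. Let $2\pi/\tau$ be the length of the circle, where $\tau>0$ is small and fixed. Then the construction works for every large neck length $T$, and
\[s_*=(c+o(1))e^{-\tau T}\quad\text{as }T\to\infty,\qquad c>0.\]
In particular, the path ends before the period of $\mathbb{S}^1\times E$ vanishes.
\end{theorem}

The idea is as follows. Near the circle, the metric is close to a family of resolved cones in which the area of $E$ is proportional to a function $a(\theta)$. Cohomology only sees the mean value $s$ of $a$. The other building block forces $a\approx s-\epsilon\cos\tau\theta$ with $\epsilon=ce^{-\tau T}$. So $a$ acquires a double zero when $s\approx\epsilon$. The profile $a=e\theta^2$ is scale invariant. Therefore, the non-linear terms change $e$ at each of infinitely many scales $R$, and the approximation would break down if $e$ grew as $R\to0$. The key point is a sign. Formally $R\,de/dR=6e^2$, so $e$ decays like $1/|\log R|$. The rigorous version of this statement is Proposition \ref{Flux}.

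Several ingredients have earlier sources. The form of the non-linear equation is due to Joyce \cite{Joyce}, and bubbles of variable size appear in \cite{JK}. The nodal Calabi-Yau metric and the harmonic forms on $C$ are taken from \cite{Chen}, which builds on \cite{HeinSun} and \cite{HHN}. Doubly weighted estimates near a cone with singular link are modelled on \cite{Li,Sz1}. Logarithmic convergence caused by a non-integrable Jacobi field goes back to Adams-Simon \cite{AS}. The closest analogue is the work of Sz\'ekelyhidi \cite{Sz2} on minimal hypersurfaces near the product of a line with the Simons cone, where a cubic Jacobi field plays the same role as here.

Section 2 collects background material. Section 3 constructs the building blocks, and Section 4 finds the term $\epsilon\cos\tau\theta$. Section 5 treats harmonic forms on $\R\times C$. Approximate solutions are built in Section 6 and perturbed in Section 7, up to three obstructions at each scale. Section 8 removes the obstructions and proves both theorems.

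\section{Preliminaries}

For a G$_2$ structure $\varphi$, let $\Theta(\varphi)=*_\varphi\varphi$. By Section 10.3 of \cite{Joyce},
\[\Theta(\varphi+\gamma)=\Theta(\varphi)+\Theta'_\varphi(\gamma)-Q(\gamma),\qquad
\Theta'_\varphi(\gamma)=-*\gamma+f(\gamma)\Theta(\varphi)+b(\gamma)\wedge\varphi.\]
Here the function $f(\gamma)$ and the 1-form $b(\gamma)$ are defined by $f(\gamma)\varphi=\frac73\pi_1\gamma$ and $b(\gamma)\wedge\varphi=2*\pi_7\gamma$. The term $Q$ is a smooth pointwise function vanishing to second order at $\gamma=0$. If $\varphi$ is torsion-free and $X$ is a vector field, then $\Theta'_\varphi(L_X\varphi)=L_X\Theta(\varphi)$ is closed.

\begin{lemma}\label{JoyceLemma}
(Section 10.3 of \cite{Joyce}) There is a universal $\epsilon_1>0$ with the following property. On a compact 7-manifold, let $\varphi,\varphi'$ be closed G$_2$ structures and $\Upsilon$ a closed 4-form, with $|\varphi'-\varphi|+|\Upsilon-\Theta(\varphi)|\le\epsilon_1$. If $\Theta(\varphi')-f\Upsilon-b\wedge\varphi$ is closed for some function $f$ and some 1-form $b$, then $\varphi'$ is torsion-free.
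\end{lemma}
\begin{proof}
Use the type decomposition of $\varphi'$. Since $\varphi'$ is closed, $\pi_7d\Theta(\varphi')=0$. So $df\wedge\Theta(\varphi')+\pi_7(db)\wedge\varphi'=O(\epsilon_1)(|df|+|db|)$. Let $N=\|df\|^2_{L^2}+\|db\|^2_{L^2}$. Wedging with $db$ and using $\int db\wedge df\wedge\Upsilon=0$ gives $\|\pi_7db\|^2=O(\epsilon_1)N$. Then also $\|df\|^2=O(\epsilon_1)N$. Finally, $\int db\wedge db\wedge\varphi'=0$ says that $\|\pi_{14}db\|^2=2\|\pi_7db\|^2$. So $N=0$.
\end{proof}

A Calabi-Yau threefold $(V,\omega,\Omega)$ gives the torsion-free structure $d\theta\wedge\omega+\re\Omega$ on $\R\times V$, with dual form $\frac12\omega^2-d\theta\wedge\im\Omega$.

\begin{example}\label{Cone}
(\cite{CdlO}) Let $r$ be the distance to the vertex of $(C,\omega_C,\Omega_C)$. The link is a circle bundle over $\mathbb{CP}^1\times\mathbb{CP}^1$, and
\[\omega_C=d(r^2\lambda),\qquad d\lambda=\sigma_1+\sigma_2,\]
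where $\lambda$ is a contact form and $\sigma_1,\sigma_2$ are round area forms on the factors. Define
\[\kappa=\sigma_1-\sigma_2,\qquad v_0=\int_{r=1}\lambda\wedge\sigma_1\wedge\sigma_2>0.\]
Then $\kappa$ is a closed primitive $(1,1)$-form, $\kappa\wedge d\lambda=0$ and $|\kappa|^2=2r^{-4}$. The map $\iota(z)=(iz_1,iz_2,iz_3,-iz_4)$ preserves $r,\lambda,\Omega_C$ and changes the sign of $\kappa$.

Let $Y$ be the small resolution of $C$ on which $\sigma_1$ is smooth, and let $E$ be its exceptional curve. For $a>0$, define $p_a\ge a$ by $(p_a-a)^2(p_a+2a)=r^6$. Then
\[\omega_a=d(p_a\lambda)+a\kappa=d((p_a-a)\lambda)+2a\sigma_1\]
and $\Omega_C$ form a Calabi-Yau structure on $Y$. It is a rescaling of the one with $a=1$, at length scale $\sqrt a$. The 1-form $(p_a-a)\lambda$ is smooth on $Y$. So is
\[N_a=\lambda\wedge\left(\tfrac12(p_a^2-a^2)d\lambda+a(p_a-a)\kappa\right),\]
and $d_YN_a=\frac12\omega_a^2$. For $r\ge\sqrt a$, one has $p_a=r^2+O(a^2r^{-2})$, and hence
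\begin{equation}\label{Asymptotics}
\omega_a-\omega_C-a\kappa=O(a^2r^{-4}),\qquad N'_a:=N_a-N_0-ar^2\lambda\wedge\kappa=O(a^2r^{-3}).
\end{equation}
\end{example}

Let $\varphi_C$ and $\Theta_C$ be the forms of $\R\times C$. A function $w(\theta,r)$ is also viewed as an axially symmetric function on $\R^3=\R\times\R^2$. Let $R=(\theta^2+r^2)^{1/2}$. The form $d(w\kappa)$ has zero wedge product with $\varphi_C$ and $\Theta_C$, so it has type 27. Moreover,
\[*d(w\kappa)=-2r(w_\theta dr-w_rd\theta)\wedge\lambda\wedge\kappa,\]
and therefore
\begin{equation}\label{Dirichlet}
\langle d(w\kappa),d(\psi\kappa)\rangle_{L^2}=2v_0\int\nabla w\cdot\nabla\psi\;d(r^2)\,d\theta.
\end{equation}
If $w$ is harmonic in $\R^3$, define $w^*$ by $dw^*=2r(w_\theta dr-w_rd\theta)$. Then
\begin{equation}\label{Stream}
\Theta'_{\varphi_C}(d(w\kappa))=-*d(w\kappa)=d(w^*\lambda\wedge\kappa).
\end{equation}
For all the harmonic functions used below, $w^*$ can be chosen to vanish on the axis $r=0$, and this choice is made.

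A form on $C$ is homogeneous of rate $\rho$ if it is an eigenvector of the dilations and its norm scales like $r^\rho$.

\begin{proposition}\label{Rates}
(Section 5 of \cite{Chen})

(1) The harmonic 2-forms on $C$ which are homogeneous up to powers of $\log r$, with rate in $[-3,0]$, are spanned by $\kappa$, $\kappa\log r$ and closed and coclosed forms of rate $0$.

(2) The closed and coclosed homogeneous 2-forms and 3-forms with rate in $[-3,-1]$ are spanned by $\kappa$, $\lambda\wedge\kappa$ and $r^{-1}dr\wedge\kappa$.

(3) Let $\mathcal{G}$ be spanned by the forms $d\theta\wedge\gamma_2+\gamma_3$, where $\gamma_2,\gamma_3$ are closed, coclosed and homogeneous with rate in $(-1,0]$. Then $\mathcal{G}$ is spanned by $\re\Omega_C$, $\im\Omega_C$, $d\theta\wedge\omega_C$ and the forms $L_{\nabla h}\varphi_C$, where $h$ is a homogeneous harmonic function on $C$ with rate in $(1,2]$.
\end{proposition}
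\begin{proof}
Part (1) is Propositions 5.6 and 5.14 of \cite{Chen}. For rates greater than $-2$, parts (2) and (3) are Corollary 5.15 of \cite{Chen}. By Proposition 5.5 of \cite{Chen}, a closed and coclosed form with rate in $[-3,-2]$ is a sum of forms coming from the cohomology of the link and of differentials of harmonic forms with rate in $[-2,-1]$. These differentials vanish by (1) and Proposition 5.10 of \cite{Chen}.
\end{proof}

Using also $r\partial_r$, the Reeb field and $\theta\partial_\theta$, every $K\in\mathcal{G}$ can be written as $L_{X_K}\varphi_C$, with $X_K$ linear in $K$. The forms $L_{\nabla h}\varphi_C$ have type 27, and the other three generators are parallel. So $f(K)$ is constant and $b(K)$ is a constant multiple of $d\theta$.

The weighted theory of Lockhart-McOwen \cite{LM} is used in the form of Theorem 2.19 of \cite{Chen}. On a conical or cylindrical end, a solution of an elliptic equation decays at any non-critical rate allowed by the right hand side, after subtracting terms asymptotic to homogeneous solutions at the intermediate critical rates. Both these terms and the remainder are bounded in terms of the data.

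\section{The matching problem}

\begin{proposition}\label{Matching}
There is a hyperk\"ahler K3 surface $(S,\omega^I,\omega^J,\omega^K)$ such that:

(1) $S_+=(S,\omega^I,\omega^J+i\omega^K)$ is a smooth cubic section of the nodal quadric $X_+\subset\mathbb{CP}^4$, and $[\omega^I]$ is the hyperplane class $E_1+E_2$. Here $E_1,E_2$ are cut out by the two families of planes in $X_+$.

(2) $S_-=(S,\omega^J,\omega^I-i\omega^K)$ is a smooth quartic in $\mathbb{CP}^3$, and $[\omega^J]$ is proportional to the hyperplane class.

In particular, $E_1-E_2$ is an anti-self-dual class.
\end{proposition}
\begin{proof}
Consider the lattice with basis $E_1,E_2,H$, where $E_1\cdot E_2=3$, $H^2=4$ and the other products vanish. It embeds primitively into three hyperbolic planes, and so into the K3 lattice. Let $u$ be a very general positive real vector orthogonal to it. The integral classes orthogonal to $E_1+E_2$, $H$ and $u$ are the multiples of $E_1-E_2$, which has square $-6$. By the Torelli theorem (Theorem 4.2 of \cite{Chen}), there is a hyperk\"ahler structure whose classes are $E_1+E_2$, a positive multiple of $H$ and a multiple of $u$.

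The Picard lattices of $S_+$ and $S_-$ are $\langle E_1,E_2\rangle$ and $\langle H,E_1-E_2\rangle$. By \cite{SD}, a primitive ample class of square at least 4 is very ample unless some elliptic curve has degree 1 or 2. Here all degrees are divisible by 3 and by 4 respectively. So $S_-$ is a quartic, and $S_+$ is the complete intersection of a quadric and a cubic. There are no $(-2)$-curves on $S_+$, so $E_1,E_2$ are elliptic pencils. The four products of their sections are independent and satisfy a quadratic relation of rank 4. Thus the quadric has one node, which is not on $S_+$.
\end{proof}

Let $Z_+$ be the blow-up of $X_+$ along the base curve of a general pencil of cubic sections containing $S_+$, and let $V_+=Z_+\setminus S_+$. Smoothing the quadric gives a family as in Theorem 1.1 of \cite{Chen}. That theorem provides a Calabi-Yau structure on $V_+$ and $\nu>0$ such that, with all derivatives,
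\[(\omega_+,\Omega_+)=(dt\wedge d\vartheta+\omega^I,(d\vartheta-idt)\wedge(\omega^J+i\omega^K))+O(e^{-\nu t})\]
on the end, where $e^{t+i\vartheta}$ is the parameter of the pencil. In a holomorphic chart at the node, it gives $(\omega_+,\Omega_+)=(\omega_C,\Omega_C)+O(r^\nu)$.

The second cohomology of the smooth part of $V_+$ is spanned by $E_1,E_2$. So it injects into $H^2(S)$. A real multiple of $E_1-E_2$ restricts to $[\kappa]$ near the node. Let $k$ be the anti-self-dual harmonic form on $S$ in this class.

The next goal is to choose the other block so that its slowest decaying term points in the direction of $k$.

\begin{proposition}\label{Minus}
For small $\tau>0$, there is a pencil of quartics containing $S_-$, with smooth base curve, such that the complement $V_-$ of $S_-$ in the blow-up has a Calabi-Yau structure satisfying
\begin{align*}
\omega_-&=dt\wedge d\vartheta+\omega^J+O(e^{-3\tau t/2}),\\
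\Omega_-&=(d\vartheta-idt)\wedge(\omega^I-i\omega^K-zk)+O(e^{-3\tau t/2})
\end{align*}
with all derivatives. Here $z=e^{-\tau(t+i\vartheta)}$, and $\vartheta$ has period $2\pi/\tau$.
\end{proposition}
\begin{proof}
Write $S_-=\{F=0\}$. Let $\Omega_z$ be the residue 2-form on $S_z=\{F+zF_1=0\}$, with the constant factor chosen so that $\Omega_0=\omega^I-i\omega^K$. By \cite{Griffiths}, every class in $H^{2,0}\oplus H^{1,1}_{\mathrm{prim}}$ is the derivative of $[\Omega_z]$ at $0$ for some quartic $F_1$. Choose this derivative to be $-[k]$. Adding to $F_1$ an element of the Jacobian ideal and a suitable multiple of $F$ does not change it. Since the Jacobian ideal has no base points, the base curve can be made smooth by Bertini's theorem.

Near $S_-$, let $\omega_{\mathrm{sf}}$ be a smooth closed $(1,1)$-form which restricts to the Ricci-flat metric in the class $[\omega^J]$ on each $S_z$. Let $X$ be the lift of $\partial_z$ which is $\omega_{\mathrm{sf}}$-orthogonal to the fibers. Trivialize the family so that $\partial_z=X$ along $S_-$. Then $L_X\omega_{\mathrm{sf}}$ vanishes on the fibers, and $\bar X\lrcorner(dz\wedge\Omega_z)=0$. So, in the cylindrical metric,
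\[\omega_{\mathrm{sf}}=\omega^J+O(|z|^2),\qquad
\frac{dz}{z}\wedge\Omega_z=\frac{dz}z\wedge(\Omega_0+z\dot\Omega)+O(|z|^2),\]
where $\dot\Omega$ is a closed 2-form on $S$ in the class $-[k]$. The integral $\int\Omega_z\wedge\bar\Omega_z$ is constant to first order. Differentiating the relations between $\omega_{\mathrm{sf}}$, $\Omega_z$ and $\bar\Omega_z$ on the fibers therefore shows that $\dot\Omega$ has zero wedge product with $\omega^J,\Omega_0,\bar\Omega_0$. So $\dot\Omega$ is anti-self-dual, and $\dot\Omega=-k$.

Let $\Omega_-=(d\vartheta-idt)\wedge\Omega_z$. The form $\omega'=dt\wedge d\vartheta+\omega_{\mathrm{sf}}$ solves the Monge-Amp\`ere equation up to $O(|z|^2)$. The Calabi-Yau metric constructed in Section 4 of \cite{HHN} equals $\omega'+i\partial\bar\partial v$ on the end, with $v$ decaying exponentially. The cylindrical Laplacian of $v$ is $O(|z|^2+|z||\nabla^2v|+|\nabla^2v|^2)$. If $4\tau^2$ is less than the first eigenvalue of $S$, the only critical rate in $(0,2\tau)$ is $\tau$. Iterating the weighted theory gives $v=\re(cz)+O(e^{-3\tau t/2})$, and the first term is pluriharmonic.
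\end{proof}

Let $\varphi_\pm$ be the product structures on $M_+=(\R/\frac{2\pi}{\tau}\mathbb{Z})\times V_+$ and $M_-=(\R/2\pi\mathbb{Z})\times V_-$. Identify their ends by
\[(\theta_-,t_-,\vartheta_-)=(\vartheta_+,T-t_+,\theta_+),\]
and write $\theta=\theta_+$, $t=t_+$. The two limits at infinity become the same structure $\varphi_\infty$. By Proposition \ref{Minus},
\begin{equation}\label{Incoming}
\varphi_-=\varphi_\infty-e^{-\tau T}d(\tau^{-1}e^{\tau t}\sin(\tau\theta)k)+O(e^{-3\tau t_-/2}).
\end{equation}
Let $M_0$ be the glued space. Let $M$ be obtained by replacing the singular circle by $\mathbb{S}^1\times E$. This is an ordinary twisted connected sum. The base curves have genus 28 and 33. So Theorem 2.5 of \cite{KLee} gives $\pi_1(M)=0$, $b_2(M)=0$ and $b_3(M)=56+66+23=145$.

\section{The first order solution}

This section continues the second term of \eqref{Incoming} to the node. From now on, $\mu>0$ is a small number independent of $T$.

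\begin{proposition}\label{Alpha}
For small $\tau>0$, there are real coclosed primitive $(1,1)$-forms $\alpha_0,\alpha_1$ on the smooth part of $V_+$, and a constant $c>0$, such that:

(1) $d\alpha_0=0$ and $(\Delta+\tau^2)\alpha_1=0$.

(2) $\alpha_0-k$ and $\alpha_1-c^{-1}e^{\tau t}k$ decay exponentially on the end.

(3) Near the node, for some $\gamma_0$ with $d\theta\wedge\gamma_0\in\mathcal{G}$ of rate $0$,
\[\alpha_0=\kappa+O(r^{\mu-2}),\qquad\alpha_1=\alpha_0+\tfrac14\tau^2r^2\kappa+\gamma_0+O(r^\mu).\]
\end{proposition}
\begin{proof}
Using a Hermitian metric on the line bundle with class $E_1-E_2$, choose a closed $(1,1)$-form on the smooth part of $Z_+$ which equals $\kappa$ near the node and restricts to $k$ on $S_+$. Its trace is $O(r^{\nu-2})$ at the node and decays exponentially. The scalar Laplacian is surjective if linear growth at infinity is allowed, and $i\partial\bar\partial t=0$. So the trace can be removed by adding $i\partial\bar\partial v$, where $v$ is a constant plus $O(r^\mu)$ at the node. This gives $\alpha_0$.

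Extend $t$ to a smooth function which vanishes near the node. Write
\[(\Delta+\tau^2)(\cosh(\tau t)\alpha_0)=\tau^2g_\tau.\]
The left side would vanish for the form $k$ on the exact cylinder, and $|\tau\sinh\tau t|\le\tau^2|t|\cosh\tau t$. So $g_\tau$ decays exponentially and is bounded in $L^2$ as $\tau\to0$. Using the Friedrichs extension of $\Delta$ on primitive $(1,1)$-forms, let $u_\tau=\tau^2(\Delta+\tau^2)^{-1}g_\tau$. Then
\[\|u_\tau\|_{L^2}\le\|g_\tau\|_{L^2},\qquad\|du_\tau\|_{L^2}\le\tau\|g_\tau\|_{L^2},\]
and $u_\tau$ decays exponentially. Let $\alpha^\tau=\cosh(\tau t)\alpha_0-u_\tau$. By Proposition \ref{Rates}(1),
\[\alpha^\tau=A_\tau\kappa+O(r^{\mu-2})\]
uniformly in $\tau$. There is no term $\kappa\log r$ because its differential is not in $L^2$.

Any local limit of $u_\tau$ as $\tau\to0$ is closed and in $L^2$. Its periods on $S$ vanish, so it is exact. Hence it has no $\kappa$ term at the node. Thus $A_\tau\to1$. Define $\alpha_1=\alpha^\tau/A_\tau$ and $c=2A_\tau$.

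On the cone, $\Delta(r^2\kappa)=-4\kappa$. So both $\alpha_1-\alpha_0-\frac14\tau^2r^2\kappa$ and its Laplacian are $O(r^{\mu-2})$. Now (3) follows from Proposition \ref{Rates}(1). Finally, the 1-form $d^*\alpha_1$ is $O(r^{-1})$ at the node, decays exponentially, and is killed by $\nabla^*\nabla+\tau^2$. Integration by parts shows that it vanishes.
\end{proof}

Fix a small $\tau<\nu/20$, and define $\epsilon=ce^{-\tau T}$. For $|s|\le2\epsilon$, let
\[\xi_+=s\,d\theta\wedge\alpha_0-\epsilon\,d(\tau^{-1}\sin(\tau\theta)\alpha_1)+\epsilon L_X\varphi_+,\qquad\zeta_+=\Theta'_{\varphi_+}(\xi_+).\]
Here $X$ is $X_{d\theta\wedge\gamma_0}$, cut off outside a fixed neighborhood of the point $\theta=r=0$. The 2-form $\sin(\tau\theta)\alpha_1$ is harmonic, coclosed and of type 14. So its differential is coclosed and of type 27. The same holds for $d\theta\wedge\alpha_0$. Thus both $\xi_+$ and $\zeta_+$ are closed.

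\begin{proposition}\label{Neck}
There are closed forms $\Phi$ and $\Upsilon$ on the smooth part of $M_0$ which equal $\varphi_++\xi_+$ and $\Theta(\varphi_+)+\zeta_+$ for $t\le T/10$. Outside any fixed neighborhood of the circle, $\Theta(\Phi)-\Upsilon=O(\epsilon^{1+\mu})$ in $L^2$ and in every $C^m$. Moreover, $[\Phi]$ is an affine function of $s$.
\end{proposition}
\begin{proof}
Since $[k]\cdot H=0$, the class $[d\vartheta_-\wedge k]$ extends to $V_-$ by Lemma 2.6 of \cite{KLee}. By Hodge theory (Section 6.4 of \cite{Melrose}), there is a closed and coclosed 3-form $\xi_-$ on $V_-$ converging exponentially to $d\vartheta_-\wedge k$. On $M_-$, the components $f(\xi_-)$ and $b(\xi_-)$ are harmonic and decay. So they vanish. On $M_-$, use the closed forms $\varphi_-+s\xi_-$ and $\Theta(\varphi_-)-s*\xi_-$.

The quadratic errors are $O(\epsilon^2)$ on $M_-$ and $O(\epsilon^2e^{2\tau t})=O(\epsilon^{9/5})$ on $M_+$. On $T/10\le t\le T/10+1$, the two 3-forms differ by $O(\epsilon^{1+2\mu})$, by \eqref{Incoming} and Proposition \ref{Alpha}(2). Hence so do the two 4-forms. Both 3-forms are cohomologous there to $\varphi_\infty+s\,d\theta\wedge k$, and both 4-forms to $\Theta(\varphi_\infty)-s*(d\theta\wedge k)$. So they can be joined by cutting off small primitives. The $L^2$ estimate loses only a factor $\sqrt T$.
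\end{proof}

\section{Harmonic forms on the product of a line with the nodal cone}

The harmonic polynomials
\[H_1=\theta,\qquad H_2=\tfrac12\theta^2-\tfrac14r^2,\qquad H_3=\tfrac13\theta^3-\tfrac12\theta r^2\]
satisfy $\partial_\theta H_j=\theta^{j-1}$ on the axis. Let $\mathcal{P}$ be their span. Identify $P\in\mathcal{P}$ with $d(P\kappa)$, and let $\mathcal{K}=\mathcal{P}\oplus\mathcal{G}$.

\begin{proposition}\label{Liouville}
Let $0<\delta<\frac12$, and let $\gamma$ be a closed and coclosed 3-form.

(1) If $|\gamma|\le Cr^{-2-\delta}(1+R)^{2+\delta}\log(2+R)$ on $\R\times C$, then $\gamma\in\mathcal{K}$. An element of $\mathcal{K}$ which is $O(r^{-2-\delta})$ outside a ball is zero.

(2) If $|\gamma|\le C(1+r)^{-2-\delta}$ on $\R\times Y$, then $\gamma=0$.
\end{proposition}
\begin{proof}
The difference $\gamma^h=\gamma(\theta+h)-\gamma(\theta)$ is coclosed and is the differential of $\int_0^h\partial_\theta\lrcorner\gamma(\theta+x)dx$. Integrate by parts with a cut-off function. The boundary term at the axis is $O(r^{1-2\delta})$ and disappears. So
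\[\|\gamma^h\|_{L^2(R\le\rho)}\le C|h|\rho^{-1}\|\gamma\|_{L^2(R\le3\rho)}\]
for large $\rho$. Iterating, all sufficiently high differences vanish. So $\gamma$ is a polynomial in $\theta$. Its top term is $\theta^j(d\theta\wedge\gamma_2+\gamma_3)$, where $\gamma_2,\gamma_3$ are closed and coclosed.

In (1), $\gamma_2$ and $\gamma_3$ are $O(r^{-2-\delta})$ at the vertex and $O(r^{-j}\log r)$ at infinity. So they are sums of homogeneous forms with rates in $[-2-\delta,-j]$. If $j\ge1$, Proposition \ref{Rates}(2) shows that $j\le2$ and that the top term is removed by subtracting a multiple of $d(H_{j+1}\kappa)$. If $j=0$, then $\gamma\in\R H_1\oplus\mathcal{G}$. The last claim holds because $\mathcal{K}$ is spanned by homogeneous forms of rate at least $-2$.

In (2), $j=0$. By Proposition \ref{Rates}(2), the only terms at infinity which are not in $L^2$ are multiples of $\lambda\wedge\kappa$ and its Hodge dual. They are detected by the periods of $\gamma_3$ and $*\gamma_3$ on the 3-sphere in the link. This sphere bounds in $Y$, so $\gamma_2,\gamma_3\in L^2$. By \cite{Lockhart}, the space of $L^2$ harmonic 2-forms is $H^2_c(Y)=0$, and the space of $L^2$ harmonic 3-forms injects into $H^3(Y)=0$.
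\end{proof}

The next goal is to measure the $\mathcal{K}$ component of a form at a given scale. Fix an axially symmetric function $\chi:\R^3\to[0,1]$ which equals 1 for $R\le1$, vanishes for $R\ge2$, and is independent of $r$ near the axis. Given $R_0>0$, define for $n\in\mathbb{Z}$
\[R_n=4^{-n}R_0,\quad\chi_n=\chi(\cdot/R_n),\quad\hat\chi_n=\chi(2\cdot/R_n),\quad\mathcal{A}_n=\{R_n/2\le R\le R_n\}.\]
So $d\hat\chi_n$ is supported in $\mathcal{A}_n$, and $d\chi_n$ is supported between $\mathcal{A}_n$ and $\mathcal{A}_{n-1}$. For $K\in\mathcal{K}$, let $|K|_n=\sup_{\mathcal{A}_n}(r/R_n)^2|K|$. On $\mathcal{P}$, the norm $|\sum c_jH_j|_n$ is equivalent to $\sum|c_j|R_n^{j-3}$. Define the closed truncation of $K$ by
\[K^{[n]}=d(\chi_nP\kappa)\quad\text{if }K=P\in\mathcal{P},\qquad K^{[n]}=L_{\chi_nX_K}\varphi_C\quad\text{if }K\in\mathcal{G}.\]
For $j=1,2,3$, let $G_j=R^{-2j-1}H_j$ and $\psi_{n,j}=(\hat\chi_{n-1}-\hat\chi_n)G_j$.

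\begin{lemma}\label{Measure}
There are linear maps $\Lambda_n$ from 3-forms on $\mathcal{A}_n$ to $\mathcal{K}$, related to each other by scaling and equal to the identity on $\mathcal{K}$. They are given by integration against forms of size $O(r^{-2})$. The coefficient $\Lambda_{n,j}$ of $H_j$ satisfies
\begin{equation}\label{Green}
\langle d(\psi_{n,j}\kappa),\gamma\rangle_{L^2}=m_j(\Lambda_{n,j}\gamma-\Lambda_{n-1,j}\gamma)
\end{equation}
for all closed $\gamma=O(r^{-2-\delta})$, with constants $m_j>0$.
\end{lemma}
\begin{proof}
The function $G_j$ is a multiple of $\partial_\theta^j(1/R)$. So $G_j^*$ is a multiple of $\partial_\theta^j(\theta/R)$, which is $O(r^2)$ on both halves of the axis. By \eqref{Stream}, the form
\[\Xi_{n,j}=*d(\hat\chi_nG_j\kappa)+d(\hat\chi_nG_j^*\lambda\wedge\kappa)\]
is supported in $\mathcal{A}_n$. Define $\Lambda_{n,j}\gamma=-m_j^{-1}\int\gamma\wedge\Xi_{n,j}$. Then \eqref{Green} follows from
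\begin{equation}\label{GreenForm}
\Xi_{n-1,j}-\Xi_{n,j}=*d(\psi_{n,j}\kappa)+d((\hat\chi_{n-1}-\hat\chi_n)G_j^*\lambda\wedge\kappa).
\end{equation}
Apply \eqref{Green} to $K^{[n]}$. If $K=H_i$, Green's formula gives
\[\int_{\R^3}\nabla(\chi_nH_i)\cdot\nabla\psi_{n,j}=-\int_{\R^3}G_j\,\mathrm{div}\nabla(\chi_nH_i)=(2j+1)\delta_{ij}\int_{R=1}H_j^2.\]
So, by \eqref{Dirichlet}, $\Lambda_{n,j}H_i=\delta_{ij}$ for a suitable $m_j>0$. If $K\in\mathcal{G}$, the left side of \eqref{Green} equals $-\int d(\psi_{n,j}\kappa)\wedge\Theta'_{\varphi_C}(K^{[n]})=0$. So $\Lambda_{n,j}K=0$. For the $\mathcal{G}$ component of $\Lambda_n$, take any dual basis given by forms compactly supported in the smooth part of $\mathcal{A}_n$.
\end{proof}

\section{The approximate solutions}

Define
\[R_0=\epsilon^{\mu/10},\qquad\delta=\mu^2/80,\qquad e(R)=\frac{\epsilon}{1+\epsilon\log^+(R_0/R)}.\]
Then
\begin{equation}\label{Small}
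R^{\mu/2}\le e(R)^{4\delta}\quad\text{for }R\le R_0.
\end{equation}
The approximate solution depends on the width $\eta\in(0,R_0/8]$ of the pinching region, and on parameters $x_n\in[-1,1]^3$ for $n\ge0$. All constants below are independent of $\epsilon$, $\eta$ and $x=(x_n)$.

Fix a continuous function $q$ with values in $[0,1]$, equal to $0$ on $(0,4]$ and to $1$ on $[8,\infty)$. Let $q_n=q(R_n/\eta)$ for $n\ge0$, and $q_n=0$ for $n<0$. These numbers switch off the scales below $\eta$ continuously. Note that $q_0=1$, and that for $n\ge1$, $q_n>0$ implies $q_{n-1}=1$.

Move the origin of $\theta$ to a point $\theta_0$, which is chosen below. With $I_0$ the modified Bessel function, let
\[w_0=s\theta-\epsilon\tau^{-1}\sin(\tau(\theta+\theta_0))I_0(\tau r).\]
This function is harmonic. Let $P_{-1}\in\mathcal{P}$ be the part of degree $1,2,3$ of its Taylor series. Given $d_n=\sum_jd_{n,j}H_j$ for $n\ge0$, define
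\[w=w_0+\sum_{n\ge0}\chi_nd_n,\qquad v=w_0^*+\sum_{n\ge0}\chi_nd_n^*,\qquad a(\theta)=\partial_\theta w(\theta,0).\]
Let $P_n=P_{-1}+d_0+\dots+d_n$, and let $e_n$ be the coefficient of $H_3$ in $P_n$.

\begin{definition}\label{Boxes}
Let $A>1$ be an absolute constant, to be fixed in Section 8. The box $B_n\subset\mathcal{P}$ consists of the $\sum c_jH_j$ such that
\[|c_j|R_n^{j-3}\le e(R_n)^{1+2\delta}\]
for $j=1,2$, and also for $j=3$ when $n=0$, and such that
\[-Ae_{n-1}^2-e_{n-1}R_n^{\mu/2}\le c_3\le-A^{-1}e_{n-1}^2+e_{n-1}R_n^{\mu/2}\quad\text{when }n\ge1.\]
Identify $B_n$ affinely with $[-1,1]^3$. Let $d_0\in B_0$ be the point with coordinates $x_0$. For $n\ge1$, let $d_n$ be $q_{n-1}$ times the point of $B_n$ with coordinates $x_n$. Only finitely many $d_n$ are non-zero. Choose $\theta_0$ and $s$ so that the final polynomial is
\[P_\infty=e_\infty(H_3+\eta^2H_1).\]
\end{definition}

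The quantities are determined in the following order. First come $d_{n,1}$ and $d_{n,2}$. The $H_2$ coefficient of $P_{-1}$ is $\epsilon\tau\sin\tau\theta_0$, which determines a small $\theta_0$. Then $e_{-1}=\frac12\epsilon\tau^2\cos\tau\theta_0$, and $d_{n,3}$ and $e_n$ follow by induction. Finally, the $H_1$ coefficient $s-\epsilon\cos\tau\theta_0$ determines $s$. Thus
\begin{equation}\label{Parameters}
\theta_0=O(\epsilon^{2\delta}R_0),\qquad s=\epsilon+e_\infty\eta^2+O(\epsilon^{1+2\delta}R_0^2).
\end{equation}

Let $\tR=(R^2+\eta^2)^{1/2}$ and $\tr=(r^2+a(\theta))^{1/2}$, and write $e=e(\tR)$. In this section, an $O$-estimate for a form also holds after applying any number of the operators $\tR\partial_\theta$ and $\tr\nabla_Y$ (or $r\nabla_C$, on the singular space).

\begin{lemma}\label{Profile}
For small $\epsilon$, one has $|d_n|_n\le Ce(R_n)^{1+2\delta}$, and $e_n$ is comparable to $e(R_n)$ when $R_n\ge\eta$. Moreover, $|\nabla^{m+1}w|\le C_me\tR^{2-m}$, and $a$ is comparable to $e\tR^2$ on the axis. For $n\ge1$, $R_n\ge\eta$ and $\frac12\le|\theta|\le4$,
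\begin{equation}\label{Shape}
R_n^{-2}a(R_n\theta)=e_{n-1}(\theta^2+b_n+o(1)),\qquad0\le b_n\le2,
\end{equation}
where $o(1)\to0$ uniformly as $\epsilon\to0$.
\end{lemma}
\begin{proof}
For $n\ge1$, the definition gives $e_n^{-1}=(1+O(R_n^{\mu/2}))e_{n-1}^{-1}+q_{n-1}y_n$, with $y_n\in[(2A)^{-1},2A]$. Since $\sum R_n^{\mu/2}=o(1)$, it follows that $e_n^{-1}$ is comparable to $\epsilon^{-1}+n$ as long as $R_n\ge\eta$. It also follows that $e_\infty\le2e_n$ and that $e_\infty$ is comparable to $e(\eta)$. The bound on $d_n$ now follows from \eqref{Small}.

Summing the geometric series from the inside, the coefficients of $H_1$ and $H_2$ in $P_n$ are $e_\infty\eta^2+O(e(R_n)^{1+2\delta}R_n^2)$ and $O(e(R_n)^{1+2\delta}R_n)$. Finally, $\nabla(w_0-P_{-1})=O(\epsilon R^3)$, which is $o(e\tR^2)$ for $R\le2R_0$. This proves the remaining claims for $R\le2R_0$. For $R\ge2R_0$, they follow from \eqref{Parameters}.
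\end{proof}

By Proposition \ref{Alpha}(3), near the circle,
\begin{align*}
\xi_+-d(w_0\kappa)={}&(s-\epsilon\cos\tau(\theta+\theta_0))\,d\theta\wedge(\alpha_0-\kappa)\\
&+\epsilon\,O(|\theta+\theta_0|^2+|\theta+\theta_0|r^{\mu-1}+r^\mu).
\end{align*}
Here the term $\epsilon L_X\varphi_+$ has cancelled the contribution of $\gamma_0$ at $\theta+\theta_0=0$. So this difference is $O(\epsilon(R+R_0)^2r^{\mu-2})$. By \eqref{Stream}, the same is true of $\zeta_+-d(w_0^*\lambda\wedge\kappa)$. Integration in $r$ from $r=0$ gives primitives $c_2,c_3$ of these two closed forms, with one more factor of $r$. Define
\[\xi=d(w\kappa)+d((1-\chi_0)c_2),\qquad\zeta=d(v\lambda\wedge\kappa)+d((1-\chi_0)c_3).\]
They equal $\xi_+,\zeta_+$ for $R\ge2R_0$. Let $\mathbf{1}$ be the characteristic function of $\{R\le2R_0\}$. By \eqref{Stream}, \eqref{Small} and Lemma \ref{Profile},
\begin{equation}\label{LinearError}
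\xi=O(e\tR^2r^{-2}),\qquad\Theta'_{\varphi_+}(\xi)-\zeta=O(e^{1+2\delta}\tR^2r^{-2})\mathbf{1}.
\end{equation}

The next goal is to insert $(Y,\omega_{a(\theta)})$. Let $\tilde\theta$ be a fixed small multiple of $(\eta^2+\sin^2(\tau\theta/2))^{1/2}$, and let
\[m=\tr^\mu+\tr/\tR+e^{2\delta}\mathbf{1}.\]
On $r\le2\tilde\theta$, integration in $r$ from $r=0$ gives forms $b_2,b_3$ such that
\[\varphi_++\xi=\varphi_C+a\,d\theta\wedge\kappa+db_2,\qquad\Theta(\varphi_+)+\zeta=\Theta_C+d(ar^2\lambda\wedge\kappa)+db_3.\]
Since $w$ is smooth on $\R^3$, one has $\xi-a\,d\theta\wedge\kappa=O(e\tR^2r^{-2}m)$. Together with \eqref{LinearError}, this shows that $b_2,b_3=O(rm)$ where $r$ is comparable to $\sqrt a$.

Let $\beta$ be a cut-off function of $r/\sqrt a$, equal to 0 for $r\le\sqrt a$ and to 1 for $r\ge2\sqrt a$. Let $\beta'$ be a cut-off function of $r/\tilde\theta$, equal to 1 for $r\le\tilde\theta$ and to 0 for $r\ge2\tilde\theta$. Near the circle, define
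\begin{align*}
\tp&=\varphi_++\xi+d\left(\beta'(p_a-r^2)\lambda\wedge d\theta-(1-\beta)b_2\right),\\
\tU&=\Theta(\varphi_+)+\zeta+d\left(\beta'N'_a-(1-\beta)b_3\right).
\end{align*}
Let $\varphi^a=d\theta\wedge\omega_{a(\theta)}+\re\Omega_C$. For $r\le\tilde\theta$,
\begin{equation}\label{Inner}
\tp=\varphi^a+d(\beta b_2),\qquad\tU=\Theta(\varphi^a)+d\theta\wedge\partial_\theta N_a+d(\beta b_3).
\end{equation}
So both forms are smooth on $M$. Away from the circle, extend them by $\Phi+\Phi'$ and $\Upsilon$. Here $\Phi'$ is any closed 3-form which vanishes on the chart around the circle and is $O(\epsilon^2)$ in $L^2$ and in every $C^m$.

The submanifold $\mathbb{S}^1\times E$ has codimension 4, so $H^3(M)$ injects into the cohomology of its complement. There $\tp-\Phi-\Phi'$ is exact. Hence
\begin{equation}\label{Class}
[\tp]=\upsilon+s\mathfrak{k},
\end{equation}
with $\upsilon,\mathfrak{k}$ independent of $\eta$ and $x$. The period on $\mathbb{S}^1\times E$ is proportional to $\int a\,d\theta=2\pi s/\tau$. As $\Phi'$ varies, $\upsilon$ covers an open subset $U$ of the hyperplane where this period vanishes.

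Near the circle, define the weight
\[W=e^{1+2\delta}\left(\min(\tR,R_0)/\tr\right)^{2+\delta}.\]
Elsewhere, extend $\tr$ and $W$ by functions comparable to $1$ and to $W_0=\epsilon^{1+2\delta}R_0^{2+\delta}$. Since $\tr\ge C^{-1}\sqrt e\,\tR$,
\begin{equation}\label{Sup}
W\le Ce^{3\delta/2}\le C\epsilon^{3\delta/2}.
\end{equation}
The metric of $\tp$ has bounded geometry at scale $\tr$. Let $\|u\|$ be the sum of $W_0^{-1}\|u\|_{L^2}$ and the supremum of the scale invariant $C^{0,1/2}$ norms of $u/W$ on balls of radius comparable to $\tr$.

\begin{proposition}\label{Error}
The 3-form $\mathcal{E}=*(\Theta(\tp)-\tU)$ satisfies $\mathcal{E}=O(W)$ and $\|\mathcal{E}\|\le C$.
\end{proposition}
\begin{proof}
Away from the circle, this follows from Proposition \ref{Neck}. Near the circle, the claim is that
\begin{equation}\label{ErrorBound}
\mathcal{E}=O(e^2\tR^4\tr^{-4}m)+O(e^{1+2\delta}\tR^2\tr^{-2})\mathbf{1}.
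\end{equation}
For $r\le C\sqrt a$, \eqref{Inner} gives $\mathcal{E}=O(m)$, as required. For $r\ge\tilde\theta$, all terms other than the one in \eqref{LinearError} are $O(e^2)$.

In between, let $h=d\theta\wedge(\omega_a-\omega_C-a\kappa)$ and $J(\varphi,\xi)=\Theta(\varphi+\xi+h)-\Theta(\varphi)-\Theta'_\varphi(\xi)$. Then
\[*\mathcal{E}=J(\varphi_+,\xi)-dN'_a+(\Theta'_{\varphi_+}(\xi)-\zeta).\]
Since $\Theta(\varphi^a)=d_YN_a-d\theta\wedge\im\Omega_C$,
\[J(\varphi_C,a\,d\theta\wedge\kappa)-dN'_a=-d\theta\wedge\partial_\theta N'_a=O(e^2\tR^3r^{-3}).\]
The derivatives of $J$ in $\varphi$ and in $\xi$ are $O(|\xi|^2+|h|)$ and $O(|\xi|+|h|)$. So the two values of $J$ differ by $O(e^2\tR^4r^{-4}m)$. This proves \eqref{ErrorBound}.

The second term of \eqref{ErrorBound} is $O(W)$. For fixed $\tR$, the ratio of the first term to $W$ is largest when $\tr$ is comparable to $\sqrt e\,\tR$. There it is $O(e^{\delta/2})$ if $R\le2R_0$, and $O(\epsilon^{\mu/2-2\delta}R_0^{-3})$ otherwise. Both are bounded. Finally, the $L^2$ norm of $W$ near the circle is $O(W_0)$.
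\end{proof}

\section{Perturbation modulo the obstructions}

The weight $W$ is almost scale invariant for $\eta<R<R_0$. So a uniform linear estimate has to deal with $\mathcal{K}$. This is done by adding, at each scale, a term which cancels the $\mathcal{K}$ component measured at the previous scale.

For $n\ge1$ with $R_n\ge\eta$, and $K\in\mathcal{K}$, define a 3-form $\mathcal{S}_nK$ on $M$ supported in $\{R_n\le R\le2R_n\}$ as follows. For $P\in\mathcal{P}$, let
\[*\mathcal{S}_nP=\beta\left(*_{\varphi_C}d(\chi_nP\kappa)+d(\chi_nP^*\lambda\wedge\kappa)\right).\]
For $K\in\mathcal{G}$, write $f(K)=f_0$ and $b(K)=b_0d\theta$. Let $f',b'$ be the corresponding components of $d\chi_n\wedge(X_K\lrcorner\varphi_C)$. On $R\le R_0$, the definition of $\tU$ provides a smooth primitive $\tilde N$. It equals $N_a-\theta\,\im\Omega_C$ where $\beta=0$, and is asymptotic to $N_0-\theta\,\im\Omega_C$. Let
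\[*\mathcal{S}_nK=\beta(f'\tU+b'\wedge\tp)-d\chi_n\wedge(f_0\tilde N+b_0\theta\tp).\]
These forms have the following three properties.

(S1) $\mathcal{S}_nK=O(|K|_n(R_n/\tr)^2)$, with all scaled derivatives.

(S2) Let $\mathcal{S}^0_nK$ be given by the same formulas on $\R\times C$, with $\beta=1$. Then $\mathcal{S}^0_nK-K^{[n]}$ is coclosed. For $K\in\mathcal{G}$, this holds because $K^{[n]}=\chi_nK+d\chi_n\wedge(X_K\lrcorner\varphi_C)$ and $\Theta'_{\varphi_C}(K^{[n]})$ is closed.

(S3) For $K\in\mathcal{G}$, up to an exact form,
\[*\mathcal{S}_nK=(f_0\chi_n+\beta f')\tU+(b_0\chi_nd\theta+\beta b')\wedge\tp.\]

For a form $\gamma$ on $M$, write $\Lambda_n\gamma$ for $\Lambda_n(\beta\gamma)$. Define the finite rank operator
\[\mathcal{S}\gamma=\sum_{n\ge0}q_n\,\mathcal{S}_{n+1}\Lambda_n\gamma.\]

\begin{proposition}\label{Linear}
For small $\epsilon$ and every 3-form $u$ of class $C^{0,1/2}$, there is a unique exact 3-form $\gamma$ of this class such that $\gamma+\mathcal{S}\gamma-u$ is coclosed. It satisfies $\|\gamma\|\le C\|u\|$.
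\end{proposition}
\begin{proof}
Let $\Pi$ be the $L^2$ projection onto exact forms. The equation is $\gamma+\Pi\mathcal{S}\gamma=\Pi u$. Since $\mathcal{S}$ has finite rank, it suffices to prove the estimate. Suppose that it fails. Then there is a sequence with $\epsilon\to0$, $\|\gamma\|=1$ and $\|u\|\to0$.

By (S1), $\|\mathcal{S}\gamma\|_{L^2}\le C\epsilon^{1+2\delta}R_0^{7/2}=o(W_0)$. So $\|\gamma\|_{L^2}=o(W_0)$. Also $\|\mathcal{S}\gamma\|\le C\sup|\gamma|/W$. By the local Schauder estimate for $d+d^*$, there are points $y$ where $|\gamma|/W$ has a positive lower bound. The $L^2$ bound forces $\tr(y)\to0$. Rescale the metric so that $\tr(y)$ becomes comparable to 1, divide $\gamma$ by $W(y)$, and pass to a subsequence. The limit, still called $\gamma$, is closed and non-zero.

Suppose first that $\tr/\tR\to0$ at $y$. The limit space is $\R\times Y$ or $\R\times C$. By (S1), $|\mathcal{S}\gamma|/W\le C(\tr/\tR)^\delta$, which tends to zero. So the limit is coclosed, and it is $O((1+r)^{-2-\delta})$ or $O(r^{-2-\delta})$ respectively. This contradicts Proposition \ref{Liouville}.

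Otherwise, $\tr(y)$ and $\tR(y)$ are comparable to $R_n$ for some $n\in\mathbb{Z}$. Rescale by $R_n$ and shift the indices by $n$. The limit space is $\R\times C$, and the shifted numbers $q_l$ converge. The ratios of the values of $e$ at neighboring scales tend to 1. So $|\gamma|\le Cr^{-2-\delta}(1+R)^{2+\delta}$. By dominated convergence, $\gamma+\sum q_l\mathcal{S}^0_{l+1}K_l$ is coclosed, where $K_l=\Lambda_l\gamma$ and $q_l|K_l|_l\le C$. By (S2),
\[\gamma^\sharp=\gamma+\sum_{l\ge0}q_lK_l^{[l+1]}+\sum_{l<0}q_l(K_l^{[l+1]}-K_l)\]
is closed and coclosed. The first sum is $O(r^{-2})$ and has bounded support. At a given point, the second sum has $O(\log(2+R))$ non-zero terms, each of size $O(R^2r^{-2})$. By Proposition \ref{Liouville}, $\gamma^\sharp\in\mathcal{K}$. Therefore $\gamma$ equals an element of $\mathcal{K}$ on each $\mathcal{A}_l$. This element is $K_l$, and
\[K_{l+1}=(1-q_l)K_l.\]

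If $n\to+\infty$, then $q_l=1$ for all sufficiently negative $l$. So all $K_l$ vanish. If $n$ is bounded above, then $q_l=0$ for all sufficiently negative $l$, and the definition of $W$ gives $\gamma=O(r^{-2-\delta})$. By Proposition \ref{Liouville}, $K_l=0$ for sufficiently negative $l$, and hence for all $l$. In both cases $\gamma=\gamma^\sharp=0$, a contradiction.
\end{proof}

\begin{corollary}\label{Solution}
For small $\epsilon$, there is a smooth exact 3-form $\gamma$ with $\|\gamma\|\le C$, depending continuously on $(\eta,x)$, such that
\begin{equation}\label{Equation}
\gamma+\mathcal{S}\gamma-(1+f(\gamma))\mathcal{E}+*Q(\gamma)\quad\text{is coclosed.}
\end{equation}
It satisfies $|\nabla^j\gamma|\le C_jW\tr^{-j}$. If the $\mathcal{P}$ component $\Lambda_n^{\mathcal{P}}\gamma$ of $\Lambda_n\gamma$ vanishes whenever $q_n>0$, then $\tp+\gamma$ is torsion-free.
\end{corollary}
\begin{proof}
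By \eqref{Sup} and Proposition \ref{Error}, the map $\gamma\mapsto f(\gamma)\mathcal{E}-*Q(\gamma)$ has Lipschitz constant $O(\epsilon^{3\delta/2})$ on any fixed ball. So Proposition \ref{Linear} and the contraction mapping theorem give $\gamma$. The higher estimates follow from elliptic regularity at scale $\tr$. One has
\[\Theta(\tp+\gamma)=(1+f(\gamma))\tU+b(\gamma)\wedge\tp-*\left(\gamma-(1+f(\gamma))\mathcal{E}+*Q(\gamma)\right).\]
By \eqref{Equation}, the last term equals $*\mathcal{S}\gamma$ up to a closed form. The final statement now follows from (S3) and Lemma \ref{JoyceLemma}.
\end{proof}

\section{The obstructions and the end of the path}

The first goal of this section is to compute the obstructions to second order in $e$. Put $d_n=0$ for $n<0$, and define
\[F_n=\sum_jF_{n,j}H_j=d_n+\Lambda^{\mathcal{P}}_n\gamma-(1-q_{n-1})\Lambda^{\mathcal{P}}_{n-1}\gamma.\]
Let $\psi_j(\theta)$ be the restriction of $(\chi(\cdot/2)-\chi(2\cdot))G_j$ to the axis.

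\begin{proposition}\label{Flux}
Fix $n_0$. Suppose that $n>-n_0$ and $R_n\ge\eta$. Let $e=e(R_n)$ and $a_n(\theta)=R_n^{-2}a(R_n\theta)$. Then
\[m_jR_n^{j-3}F_{n,j}=2v_0\int a_n^2\,\psi_j'\,d\theta+O(e^{2+\delta}+eR_n^\mu).\]
\end{proposition}
\begin{proof}
Rescale lengths by $R_n^{-1}$, so that $a$ becomes $a_n$. Let $\psi=\psi_{n,j}$. Everything takes place in $\frac12\le R\le4$. There $W\le Ce^{1+2\delta}\tr^{-2-\delta}$ and $\tr\ge C^{-1}\sqrt e$, and the volume of $\{\tr\le\rho\}$ is $O(\rho^6)$.

Let $\varpi=\kappa+d(h\lambda)$, where $h$ is a cut-off function of $r/\sqrt e$ equal to 1 for $r\le\sqrt e$ and to 0 for $r\ge2\sqrt e$. This is a smooth closed form on $Y$. Define
\[\Psi=\Psi_0+\Psi_1,\qquad\Psi_0=d(\psi_j\varpi)=\psi_j'd\theta\wedge\varpi,\qquad\Psi_1=d(\beta(\psi-\psi_j)\kappa).\]
Then $\Psi$ is an exact form on $M$, equal to $d(\psi\kappa)$ for $r\ge C\sqrt e$. Moreover, $\Psi_0=O(\tr^{-2})$ and $\Psi_1=O(\tr^{-1})$. Pair \eqref{Equation} with $\Psi$. Since $\int\Psi\wedge\tU=0$ and $\int\tr^{-2}W^2=O(e^{2+3\delta})$,
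\begin{equation}\label{Paired}
\langle\Psi,\gamma+\mathcal{S}\gamma\rangle_{L^2}=\int\Psi\wedge\Theta(\tp)+O(e^{2+\delta}).
\end{equation}

Consider the left side. The metric differs from the cone metric by $O(e\tr^{-2}+R_n^\mu)$. So the error made by passing to the cone, and by inserting or removing $\beta$, is at most
\[C\int\tr^{-2}W(e\tr^{-2}+R_n^\mu)=O(e^{2+3\delta/2}+eR_n^\mu).\]
Multiply the primitive in the last term of \eqref{GreenForm} by $\beta$. This gives an exact form on $M$, whose pairing with $\gamma$ vanishes. So, up to the same error, $\langle\Psi,\gamma\rangle=m_j(\Lambda_{n,j}\gamma-\Lambda_{n-1,j}\gamma)$. Similarly, (S2) and \eqref{Green} give $\langle\Psi,\mathcal{S}\gamma\rangle=m_jq_{n-1}\Lambda_{n-1,j}\gamma$ up to this error.

Now consider the right side. Let $\varphi_w$ be defined like $\tp$, with $\varphi_++\xi$ replaced by $\varphi_C+d(w\kappa)$. Let $c_3'$ be the radial primitive of $\Theta(\varphi_+)-\Theta_C$. Then
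\[\Theta(\tp)-\Theta(\varphi_w)-d(\beta c'_3)=O(eR_n^\mu\tr^{-2}).\]
So $\tp$ may be replaced by $\varphi_w$ at the cost of $O(eR_n^\mu)$. The claim is that
\begin{equation}\label{MainTerm}
\int\Psi\wedge\Theta(\varphi_w)=-\langle d(\psi\kappa),d(w\kappa)\rangle_{L^2}+2v_0\int a^2\psi_j'\,d\theta+O(e^{5/2}).
\end{equation}

The map $\iota$ of Example \ref{Cone} preserves $\varphi_C$ and changes the sign of $d(\psi\kappa)$. So $\iota$-invariant 4-forms have zero pairing with $d(\psi\kappa)$ on any region defined by $\theta$ and $r$. In particular, this applies to the terms of the Taylor series of $\Theta$ at $\varphi_C$ which are quadratic in $\kappa$.

Fix a small $r_1$ such that $\beta'=1$ for $r\le r_1$ in the region considered. For $r\ge r_1$, $\varphi_w$ is the sum of $\varphi_C+d(w\kappa)$ and an $\iota$-invariant form of size $O(e^2)$. So this region contributes its part of the linear term in \eqref{MainTerm}, with error $O(e^3)$.

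For $r\le r_1$, one has $\varphi_w=\varphi^a+g$, where $g=d(\beta(w-w(\theta,0))\kappa)=O(e\tr^{-1})$. There are three contributions. First, by Stokes' theorem on $Y$,
\begin{align*}
\int_{r\le r_1}\varpi\wedge\tfrac12\omega_a^2&=\int_{r=r_1}\kappa\wedge N_a=-2v_0a(p_a(r_1)-a)\\
&=-2v_0ar_1^2+2v_0a^2+O(e^3).
\end{align*}
Multiplying by $\psi_j'$ and integrating in $\theta$ gives $\int\Psi_0\wedge\Theta(\varphi^a)$. Second,
\begin{align*}
\int\Psi_1\wedge\Theta(\varphi^a)&=-2v_0\int a\,\partial_\theta(\beta(\psi-\psi_j))\,dp_a\,d\theta\\
&=-2v_0\int a\,\partial_\theta(\psi-\psi_j)\,d(r^2)\,d\theta+O(e^3|\log e|),
\end{align*}
because $\psi-\psi_j=O(r^2)$. The linear parts of these two contributions add up to $-\langle d(\psi\kappa),a\,d\theta\wedge\kappa\rangle$ on $r\le r_1$.

The third contribution is $\int\Psi\wedge(\Theta(\varphi^a+g)-\Theta(\varphi^a))$. The region $r\le C\sqrt e$ gives $O(e^3\cdot e^{-1}\cdot e^{1/2})$. Outside it, expand at $\varphi_C$. The term linear in $g$ gives the rest of the linear term in \eqref{MainTerm}. The terms quadratic in $\kappa$ give zero. By \eqref{Asymptotics}, the remainder is bounded by
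\[C\int_{\sqrt e}^{r_1}r^{-2}\cdot e^2r^{-4}\cdot er^{-1}\cdot r^5dr=O(e^{5/2}).\]
This proves \eqref{MainTerm}.

On the support of $\psi$, the function $w$ is the sum of $\chi_nd_n$ and a harmonic function. So the linear term in \eqref{MainTerm} is $-m_jd_{n,j}$ by Lemma \ref{Measure}. Substituting into \eqref{Paired} and undoing the rescaling completes the proof.
\end{proof}

\begin{corollary}\label{Inside}
Let $D_0=d_0+\Lambda_0^{\mathcal{P}}\gamma$, and $D_n=F_n$ for $n\ge1$. If $A$ is large and then $\epsilon$ is small, $D_0\in B_0$, and $D_n\in B_n$ whenever $q_{n-1}>0$.
\end{corollary}
\begin{proof}
Let $n\ge1$. For $j=1,2$, Proposition \ref{Flux} and \eqref{Small} give $R_n^{j-3}F_{n,j}=o(e^{1+2\delta})$. For $j=3$, \eqref{Shape} gives
\[\int a_n^2\psi_3'\,d\theta=-e_{n-1}^2\left(\int4\theta(\theta^2+b_n)\psi_3\,d\theta+o(1)\right).\]
The function $\theta\psi_3$ is non-negative and not identically zero. Since $0\le b_n\le2$, the last integral lies between two positive absolute constants. This determines $A$. The errors are $o(e_{n-1}^2)+o(e_{n-1}R_n^{\mu/2})$. So $D_n\in B_n$.

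For $n=0$, write $D_0=\Lambda^{\mathcal{P}}_{-n_0}\gamma+\sum_{-n_0<n\le0}F_n$. By the definition of $W$,
\[R_0^{j-3}|\Lambda_{-n_0,j}\gamma|\le C\epsilon^{1+2\delta}4^{(3-j)n_0}4^{-(2+\delta)n_0}\le C4^{-\delta n_0}\epsilon^{1+2\delta},\]
with $C$ independent of $n_0$. Fix $n_0$ so that $C4^{-\delta n_0}\le\frac12$. By Proposition \ref{Flux}, the remaining terms are $o(\epsilon^{1+2\delta})$ in the norm $|\cdot|_0$. So $D_0\in B_0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Main} and \ref{Position}]
Fix a large $T$ and a form $\Phi'$. Let $\eta_0=R_0/8$ and $0<\eta_1<\eta_0$. For $\eta\in[\eta_1,\eta_0]$, only finitely many $x_n$ matter. So $x$ ranges over a finite dimensional cube.

Define $x_0'$ as the coordinates of $D_0$ in $B_0$. For $n\ge1$, define $x_n'$ as $q_{n-1}$ times the coordinates of $D_n$ in $B_n$, and as zero if $q_{n-1}=0$. By Corollary \ref{Inside}, $(\eta,x)\mapsto x'$ is a continuous family of maps from the cube to itself. At a fixed point, $d_0=D_0$, so $\Lambda_0^{\mathcal{P}}\gamma=0$. If $n\ge1$ and $q_n>0$, then $q_{n-1}=1$. So $d_n=D_n=d_n+\Lambda_n^{\mathcal{P}}\gamma$. By Corollary \ref{Solution}, every fixed point gives a torsion-free structure $\tp+\gamma$. Its holonomy is G$_2$ because $M$ is simply connected \cite{Joyce}.

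By Browder's theorem \cite{Browder}, for such a family of maps there is a connected set of fixed points $(\eta,x)$ meeting both $\eta=\eta_0$ and $\eta=\eta_1$. By \eqref{Class}, its image in $\mathcal{T}(M)$ lies over the line $\upsilon+\R\mathfrak{k}$. The space $\mathcal{T}(M)$ is Hausdorff and the period map is a local homeomorphism. So each component of the preimage of this line is mapped homeomorphically to an open interval. The solutions with $\eta=\eta_0$ form a compact set, which meets only finitely many components. Letting $\eta_1\to0$, one component contains both a solution with $\eta=\eta_0$ and solutions $\varphi_i$ with $\eta\to0$. Let $s^*$ and $s_i$ be their parameters.

Pass to a subsequence so that $s_i\to s_*$ and so that $\theta_0$ and each $d_n$ converge. By \eqref{Parameters},
\[s_*=\epsilon+O(\epsilon^{1+2\delta}R_0^2),\qquad s^*\ge\epsilon+C^{-1}\epsilon R_0^2.\]
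So $0<s_*<s^*$, and $s_*$ is as stated in Theorem \ref{Position}.

By \eqref{Inner}, \eqref{Sup} and Corollary \ref{Solution}, $|\mathrm{Rm}|\le C\tr^{-2}$ everywhere. Near $\mathbb{S}^1\times E$, the metric is $C^2$-close at scale $\sqrt a$ to the non-flat product $\R\times(Y,\omega_a)$. So the curvature there is comparable to $1/a(\theta)$. Since $a(0)=e_\infty\eta^2\to0$, the curvature of $\varphi_i$ is unbounded. Hence $s_*$ is the lower end of the interval, and the path does not extend to it.

Let $\Sigma$ be the copy of $E$ over the limit of $\theta_0$. On compact subsets of $M\setminus\Sigma$, the function $\tr$ has a positive lower bound. So a subsequence of $\varphi_i$ converges smoothly there, and the limit satisfies all the estimates above with $\eta=0$. The set $\{R\le\rho\}$ has diameter $O(\rho+\eta)$. Therefore the completion adds one point $o$, and the convergence holds in the Gromov-Hausdorff sense.

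The manifold $M\setminus\Sigma$ is simply connected. A parallel 1-form on it is the differential of a Lipschitz harmonic function, and vanishes by integration by parts. A simply connected manifold with a torsion-free G$_2$ structure and no parallel 1-form has holonomy G$_2$ \cite{Bryant}. This proves (1).

As $R\to0$, $e(R)$ is comparable to $1/|\log R|$. So $a(\theta)/\theta^2\to0$, and $W\to0$ by \eqref{Sup}. Thus the rescalings of $M_*$ at $o$ converge to $\R\times C$. The maximum of the curvature at distance $R$ is comparable to $(e(R)R^2)^{-1}$. This proves (2).

Finally, the open set $\mathcal{O}=\{R<R_0\}\subset M$ retracts onto a 2-sphere. So $\varphi_i$ and $\Theta(\varphi_i)$ are exact on it. A non-zero calibrated cycle has a positive period. Hence its support contains a point outside $\mathcal{O}$. Near such a point, the geometry is bounded independently of $i$. Since calibrated integral cycles are stationary, the monotonicity formula gives a positive lower bound for the volume. This proves (3).
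\end{proof}

\begin{remark}
The path has finite length for the volume normalized $L^2$ metric, by an argument of Langlais \cite{Langlais}. This metric is the Hessian of $\mathcal{F}=-3\log\mathrm{Vol}$ in the affine coordinates of $H^3(M,\R)$. The derivative $d\mathcal{F}/ds=-\mathrm{Vol}^{-1}\,\mathfrak{k}\cup[\Theta(\varphi)]$ is bounded along $s_i$, because $\mathfrak{k}$ has a representative vanishing near $\Sigma$. So the path has finite energy, and therefore finite length.
\end{remark}

\begin{remark}
The convergence in Theorem \ref{Main} is proved along a sequence of times. The theorems do not exclude other G$_2$ metrics on $M$ with $s\le s_*$. They also do not address the conjecture of Donaldson and Witten, recorded in \cite{Chen}, that the circle of nodes can be replaced by isolated singularities with link $\mathbb{S}^3\times\mathbb{S}^3$. That conjecture concerns the deformation of the node rather than its small resolution.
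\end{remark}

\end{document}
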